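\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\title{Rationally Connected Varieties without Rational Surfaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bN{{\mathbb N}}
\def\bP{{\mathbb P}}
\def\bZ{{\mathbb Z}}
\def\bk{{\mathbf k}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cO{{\mathcal O}}

\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\wid}{wd}
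\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\begin{abstract}
Over any algebraically closed field of characteristic $p>0$, and in every sufficiently large dimension, we construct a smooth projective rationally connected variety whose rational curves have bounded degree. It contains no rational surface, and even no unirational surface. This settles the characteristic $p$ form of a conjecture of Koll\'ar. The examples are complete intersections of equations $F(x^q,x)=0$, where $q$ is a large power of $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. Following Koll\'ar--Miyaoka--Mori \cite{KMM} and \cite[Def.~IV.3.2]{KolBook}, one calls $X$ \emph{rationally connected} if there is a family of rational curves on $X$ that joins two general points. Unirational varieties have this property. They are moreover covered by unirational subvarieties of every smaller dimension, whereas the definition of rational connectedness only provides curves.

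Koll\'ar \cite[Prob.~56]{KolSimple} raised the following problem: \emph{Is there a rationally connected variety of dimension at least two that contains no rational surface?} In \cite[\S 7]{KolICM}, working over $\bC$, he conjectured that there are many.

The known results over $\bC$ exclude rational surfaces of particular kinds. For a smooth hypersurface of degree $n\geq 5$ in $\bP^n$, Beheshti and Starr \cite{BS} showed that a general point lies on no generically finite image of a del Pezzo surface under a morphism, and on no surface swept out by a pencil of smooth $(n-1)$-normal rational curves. Beheshti and Riedl \cite[Thm.~1.2]{BR} showed that a very general hypersurface in $\bP^n$, with $n$ large and degree close to $n$, receives no generically finite morphism from the members of a family of rational surfaces fixed in advance. The difficulty is to treat all rational surfaces at once.

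In characteristic $p$, equations involving a power $q$ of $p$ often behave as if their degree were small. Shioda \cite{Shioda} found unirational Fermat surfaces of general type in this way. Cheng \cite{Cheng} proved that a general complete intersection of equations of this kind is unirational when its dimension is large enough in terms of the shape of the equations.

We consider the complete intersections
\begin{equation}\label{eqX}
X_{F,q}=\{x\in \bP^{N-1} : F_1(x^{(q)},x)=\dots=F_r(x^{(q)},x)=0\},
\end{equation}
where $x^{(q)}=(x_1^q,\dots,x_N^q)$ and the $F_i$ are general forms of bidegree $(d,d)$. We take $r$ very large and keep $N/r$ of order $d^3$. In this range $X_{F,q}$ is rationally connected, and for $q$ large we can bound all of its rational curves.

\begin{theorem}[Theorem \ref{theoremmain}]\label{theoremintro}
Let $m\geq 2$. There is an integer $n_0$ such that, for every $n\geq n_0$ and every algebraically closed field $k$ of characteristic $p>0$, there is a smooth complete intersection $X$ of dimension $n$ over $k$ with the following properties.
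\begin{enumerate}
\item Any $m$ general points of $X$ lie on an irreducible rational curve. In particular, $X$ is rationally connected.
\item $X$ contains no unirational surface.
\item The rational curves on $X$ have bounded degree.
\end{enumerate}
\end{theorem}

The case $m=2$ solves Koll\'ar's problem in every positive characteristic. Statement (2) concerns all surfaces in $X$, including those that miss a general point, and the field $k=\overline{\bF}_p$ is allowed. More generally, for each $j\geq 1$ we obtain varieties in which $m$ general points lie on a rational $j$-fold, and which contain no unirational $(j+1)$-fold. The examples are of general type, so they are not separably rationally connected. The theorem says nothing about the conjecture over $\bC$; see Remark \ref{remarklimits}.

\begin{corollary}[Corollary \ref{corollarymain}]
The variety $X$ can be chosen so that every rational map to $X$ from a smooth projective separably rationally connected variety has image of dimension at most one.
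\end{corollary}

The order $d^3$ comes from a count of conditions. Suppose that the coordinates of a curve $x(s)$ are polynomials of small degree in $s$ and $s^q$. Then $(x^{(q)},x)$ depends on the three quantities $s,s^q,s^{q^2}$, so the curve imposes $O(d^3)$ conditions on each $F_i$. A surface imposes at least a constant times $d^4$ conditions. A count of parameters therefore rules out surfaces whose linear span is small compared with $r$, but it gives no information on the others. The main step is to prove that every rational curve on $X_{F,q}$ has small span. We filter $k(s)$ by degree and by the subfields of $p^i$-th powers. These two filtrations are linearly disjoint in the limit $q\to\infty$, and this lets us build up the span of the curve in a bounded number of small steps.

The use of an ultraproduct of Frobenius maps comes from Hrushovski \cite{Hru}, and points of bounded height in difference fields were studied by Chatzidakis and Hrushovski \cite{CH}. The idea of varying only the extreme variables of a parametrization is familiar from the ruled manifold criterion in control theory, due to Sluis \cite{Sluis} and Rouchon \cite{Rouchon}. We use no theorem from these four papers.

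\subsection*{Notations}
Varieties are integral. A rational curve is the image of a nonconstant morphism from $\bP^1$. Unirational parametrizations are allowed to be inseparable.

A point of $\bP^{N-1}$ is identified with a line in $N$-space, or with a vector spanning it. For $Z\subseteq\bP^{N-1}$, we write $\spn{Z}$ for the vector subspace spanned by $Z$. A $(d,d)$-form is a bihomogeneous polynomial $g(x',x)$ of bidegree $(d,d)$. For a tuple $F=(F_1,\dots,F_r)$ of such forms, $\Gamma_F\subseteq\bP^{N-1}\times\bP^{N-1}$ is their common zero locus. The superscript $(q)$ on a vector, matrix or subspace means that all coordinates are raised to the $q$-th power.

\section{Preliminaries}

\subsection{General correspondences}
In this subsection we work over an algebraically closed field $\Omega$ of any characteristic, and $d\geq 2$. For a reduced closed subscheme $W$ of a projective space, let $h_W$ be the Hilbert function of its homogeneous coordinate ring. For $W\subseteq\bP^{N-1}\times\bP^{N-1}$ we use the Segre embedding, so that $h_W(d)$ is the number of conditions imposed by $W$ on $(d,d)$-forms. The \emph{width} of such a $W$ is
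$$\wid(W)=\max\{\dim\spn{\pr_1W},\ \dim\spn{\pr_2W}\}.$$
The first lemma is a form of Castelnuovo's classical estimate.

\begin{lemma}\label{lemmahilbert}
If $W\subseteq\bP^{N-1}\times\bP^{N-1}$ is a subvariety of dimension at least $w$, then
$$h_W(d)\geq\frac{1}{w+1}\binom{d+w-1}{w}\wid(W).$$
\end{lemma}

\begin{proof}
Replacing $w$ by $w+1$ multiplies the right side by $(d+w)/(w+2)\geq 1$, so we may assume $\dim W=w$. We claim that a $w$-dimensional variety $V$ spanning $\bP^{b-1}$ satisfies
\begin{equation}\label{eqcastelnuovo}
h_V(i)\geq (b-w)\binom{i+w-1}{w}\qquad(i\geq1).
\end{equation}
For $w=0$ this holds for every finite set spanning $\bP^{b-1}$. Let $w\geq 1$, and let $V_1$ be the section of $V$ by a general hyperplane $\ell=0$. By Bertini's theorems \cite[Cor.~6.11]{Jou}, $V_1$ is reduced, and it is irreducible if $w\geq2$. It spans the hyperplane: if a linear form $\ell_1$ vanishes on $V_1$, then $\ell_1/\ell$ is regular on $V$, hence constant. Since $h_V(i)-h_V(i-1)\geq h_{V_1}(i)$, we get \eqref{eqcastelnuovo} by induction on $w$ and summation over $i$.

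Apply this to $W$, with $b=h_W(1)$. Multiplication by a linear form on one factor that is nonzero on $W$ is injective on the linear forms of the other factor restricted to $W$. Hence $b\geq\wid(W)$. Finally $b\geq w+1$, so $b-w\geq b/(w+1)$.
\end{proof}

\begin{definition}\label{defgeneric}
Let $\lambda$ and $M\leq N$ be positive integers. An $r$-tuple $F$ of $(d,d)$-forms is \emph{$(\lambda,M)$-generic} if the following holds for all $1\leq a\leq M$ and all subspaces $U',U\subseteq\Omega^N$ of dimension $a$: the restrictions of $F_1,\dots,F_r$ span a subspace of codimension at most $\lambda a$ in the space of $(d,d)$-forms on $U'\times U$.
\end{definition}

This is a first-order condition on the coefficients of $F$. It is therefore preserved by ultraproducts and by extensions of algebraically closed fields. It implies
\begin{equation}\label{eqgeneric}
h_W(d)\leq\lambda\wid(W)\quad\text{for every closed subset $W\subseteq\Gamma_F$ with $\wid(W)\leq M$.}
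\end{equation}

\begin{lemma}\label{lemmageneric}
If $r\geq 2\binom{M+d-1}{d}^2$ and $4N\leq\lambda r$, then a general $F$ is $(\lambda,M)$-generic.
\end{lemma}

\begin{proof}
Fix $a\leq M$, and put $\mu=\binom{a+d-1}{d}^2\leq r/2$ and $t=\lambda a+1$. We may assume $t\leq\mu$. For fixed $(U',U)$, restriction is a linear surjection from the space of tuples $F$ to the space of $\mu\times r$ matrices. The matrices of rank at most $\mu-t$ have codimension
$$t(r-\mu+t)>\lambda ar/2\geq 2aN.$$
The pairs $(U',U)$ form a projective variety of dimension less than $2aN$. So the tuples that fail the condition for some pair form a proper closed subset.
\end{proof}

The next lemma will control the growth of the span at each step. Let $\Gr$ be the Grassmannian of $a$-dimensional subspaces of $\Omega^N$.

\begin{lemma}\label{lemmagrid}
Assume that $F$ is $(\lambda,M)$-generic and that $a(\lambda a+1)\leq M$. Let $Z\subseteq\Gamma_F\times\Gr\times\Gr$ be a subvariety such that
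\begin{enumerate}
\item every point $(x',x,A',A)$ of $Z$ satisfies $x'\in A'$ and $x\in A$;
\item the closure of the image of $Z$ in $\Gr\times\Gr$ is a product $T'\times T$.
\end{enumerate}
Then at least one of the two projections of $Z$ to $\bP^{N-1}$ spans a vector space of dimension at most $\lambda a^2$.
\end{lemma}

\begin{proof}
Suppose that both spans are larger, and put $D=\lambda a+1$. We take points in an algebraically closed extension of $\Omega$ of infinite transcendence degree. Let $(A'_1,\dots,A'_D,A_1,\dots,A_D)$ be a generic point of $T'^D\times T^D$ over $\Omega$. For $1\leq i,l\leq D$, let $\Omega_{il}$ be the field generated over $\Omega$ by all these subspaces except $A'_i$ and $A_l$. Then $(A'_i,A_l)$ is generic in $T'\times T$ over $\Omega_{il}$. By (2), it lifts to a point $(x'_{il},x_{il},A'_i,A_l)$ that is generic in $Z$ over $\Omega_{il}$.

The subspace $\sum_{l'\neq l}A_{l'}$ is defined over $\Omega_{il}$ and has dimension at most $\lambda a^2$. So it does not contain the second projection of $Z$, and by genericity it does not contain $x_{il}$. Choose a linear form $\ell$ that vanishes on this subspace but not at $x_{il}$. In the same way, choose $\ell'$ that vanishes on $\sum_{i'\neq i}A'_{i'}$ but not at $x'_{il}$. By (1), the form $\ell'(x')^d\ell(x)^d$ vanishes at $(x'_{i'l'},x_{i'l'})$ exactly when $(i',l')\neq(i,l)$.

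The finite set $W=\{(x'_{il},x_{il})\}\subseteq\Gamma_F$ thus has $h_W(d)=D^2$. Its width is at most $aD\leq M$. Now \eqref{eqgeneric} gives $D^2\leq\lambda aD$, a contradiction.
\end{proof}

\subsection{Height and depth}\label{subsectionbands}
Let $k$ be algebraically closed of characteristic $p$. The perfect closure of $k(s)$ is $K=\bigcup_Qk(s^Q)$, where $Q$ runs through $p^{\bZ}$. For $f\in k(s^Q)$, define the \emph{height} $\hgt(f)$ to be $Q$ times the degree of $f$ as a rational function of $s^Q$. This does not depend on $Q$. Define the \emph{depth} by
$$\dep(f)=\sup\{Q\in p^{\bZ}: f\in k(s^Q)\}.$$
Constants have height $0$ and depth $\infty$; for all other elements both numbers are finite and positive. If $f_3$ is the sum, difference, product or quotient of $f_1$ and $f_2$, then
\begin{equation}\label{eqheight}
\hgt(f_3)\leq\hgt(f_1)+\hgt(f_2),\qquad\dep(f_3)\geq\min\{\dep(f_1),\dep(f_2)\}.
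\end{equation}
Raising to the $p$-th power multiplies both height and depth by $p$.

Now let $(k_\nu)_{\nu\in\bN}$ be algebraically closed fields of positive characteristic, let $q_\nu$ be a power of the characteristic of $k_\nu$, and assume $q_\nu\to\infty$. Fix a nonprincipal ultrafilter on $\bN$; ``almost all $\nu$'' refers to it. Let $\bk\subseteq L$ be the ultraproducts of the fields $k_\nu\subseteq K_\nu$. Then $\bk$ is algebraically closed, $L$ is perfect, and
$$\sigma:L\to L,\qquad(f_\nu)\mapsto(f_\nu^{q_\nu})$$
is an automorphism preserving $\bk$. For two sequences $u,v$, write $u\preceq v$ if there is a real number $C>0$ such that $u_\nu\leq Cv_\nu$ for almost all $\nu$. We write $q$ for the sequence $(q_\nu)$.

\begin{definition}
For sequences $u,v$ of positive real numbers, put
$$B(u)=\{f\in L:u\preceq(\dep f_\nu)_\nu\},\qquad H(v)=\{f\in L:(\hgt f_\nu)_\nu\preceq v\},$$
and $E(u,v)=B(u)\cap H(v)$. We call $E(u,v)$ a \emph{band field}.
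\end{definition}

By \eqref{eqheight}, these are subfields of $L$ containing $\bk$. We have
\begin{equation}\label{eqshift}
\sigma E(u,v)=E(qu,qv).
\end{equation}

\begin{lemma}\label{lemmadisjoint}
The fields $B(u)$ and $H(v)$ are algebraically closed in $L$, and they are linearly disjoint over $E(u,v)$.
\end{lemma}

\begin{proof}
We compute in $K_\nu$ for almost all $\nu$, and drop the index $\nu$.

Suppose that $f^b+g_1f^{b-1}+\dots+g_b=0$. The polar divisor of $f$ is bounded by the sum of those of the $g_i$, so $\hgt(f)\leq\sum\hgt(g_i)$. If all $g_i$ lie in $k(s^Q)$, then $f$ is purely inseparable of degree at most $b$ over $k(s^Q)$, so $\dep(f)\geq Q/b$. Since $b$ does not depend on $\nu$, the first claim follows.

Let $f_1,\dots,f_b\in H(v)$ satisfy a nontrivial relation $\sum c_if_i=0$ with $c_i\in B(u)$. We must find one with coefficients in $E(u,v)$. We may assume that the $c_i$ are not all constant. Put
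$$Q=\min_i\dep(c_i),\qquad z=s^Q,\qquad\eta=\sum_i\hgt(f_i).$$
Choose a power $P\geq1$ of $p$ such that all $f_i$ lie in $k(t)$, where $t^P=z$. After multiplication by the product of their denominators, the $f_i$ become polynomials in $t$ of height at most $\eta$. Write these polynomials as
$$\sum_{0\leq l<P}t^lg_{li},\qquad g_{li}\in k[z].$$
Then $\hgt(g_{li})\leq\eta$. Since $1,t,\dots,t^{P-1}$ is a basis of $k(t)$ over $k(z)$, the relations among the $f_i$ over $k(z)$ form the kernel of the matrix $(g_{li})$, which has $b$ columns. This kernel is nonzero. By Cramer's rule it contains a nonzero vector $(c'_i)$ whose entries are zero or, up to sign, minors of size less than $b$. Thus $\hgt(c'_i)\leq b\eta$ and $\dep(c'_i)\geq Q$. As $\nu$ varies, the $c'_i$ define the required elements of $E(u,v)$.
\end{proof}

\begin{lemma}\label{lemmaminimal}
Let $A\subseteq L^N$ be a subspace that is not defined over $\bk$. Then there are $u,v$ such that $E(u,v)$ is the smallest band field over which $A$ is defined, and $A$ is defined over neither $E(qu,v)$ nor $E(u,v/q)$.
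\end{lemma}

\begin{proof}
Let $y_1,\dots,y_b$ be the entries of the reduced echelon basis of $A$. Then $A$ is defined over a subfield if and only if that subfield contains the $y_i$. For almost all $\nu$, the numbers $u_\nu=\min_i\dep(y_{i,\nu})$ and $v_\nu=\max_i\hgt(y_{i,\nu})$ are finite and positive. The subspace $A$ is defined over $E(u',v')$ if and only if $u'\preceq u$ and $v\preceq v'$. Both claims follow, because $q_\nu\to\infty$.
\end{proof}

Let $\Omega$ be an algebraic closure of $L$, and let $E$ be a band field or $\bk$. Being algebraically closed in the perfect field $L$, the field $E$ is perfect, and $L/E$ is a regular extension. Let $y$ be an $L$-point of a projective $\bk$-variety. Its Zariski closure over $E$ is then geometrically integral, of dimension $\trdeg E(y)/E$. We denote the base change of this closure to $\Omega$ by $\Loc(y/E)$.

For $x\in\bP^{N-1}(L)$, let $\spn{x}_E$ be the smallest subspace of $L^N$ that is defined over $E$ and contains $x$. Its extension to $\Omega$ is the span of $\Loc(x/E)$. Both $\Loc(x/E)$ and $\spn{x}_E$ can only grow when $E$ shrinks. Applying $\sigma$ to coordinates, we have
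$$\spn{\sigma x}_{\sigma E}=\sigma\spn{x}_E,\qquad\dim\Loc(\sigma x/\sigma E)=\dim\Loc(x/E).$$

\section{Rational curves on the complete intersections}

\subsection{The construction}\label{subsectionconstants}
Fix integers $m\geq2$ and $j\geq1$. Theorem \ref{theoremintro} is the case $j=1$. Choose $d\geq2$ so large that, with
$$h_0=(m+1)^2(d+1)^{2j+1},\qquad\lambda=8h_0,$$
we have
\begin{equation}\label{eqd}
\binom{d+2j+1}{2j+2}>(2j+3)\lambda.
\end{equation}
This is possible because the left side has degree $2j+2$ in $d$. Put $M=\lambda^{2^{2j+3}}$, and fix integers $r,N$ with
\begin{equation}\label{eqrN}
r\geq2\binom{M+d-1}{d}^2,\qquad h_0r\leq N\leq2h_0r.
\end{equation}
In particular $M\leq N$ and $4N\leq\lambda r$. None of these choices involves the characteristic.

Let $k$ be algebraically closed of characteristic $p>0$, and let $q$ be a power of $p$. Let $\cF$ be the affine space of $r$-tuples of $(d,d)$-forms on $k^N\times k^N$. For $F\in\cF$, define $X_{F,q}$ by \eqref{eqX}.

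\begin{lemma}\label{lemmabasic}
\begin{enumerate}
\item A general $F\in\cF$ is $(\lambda,M)$-generic, and $X_{F,q}$ is a smooth connected complete intersection of dimension $N-1-r$ that spans $\bP^{N-1}$.
\item Let $F$ be $(\lambda,M)$-generic over any algebraically closed field. Then every subvariety of $\Gamma_F$ of width at most $M$ has dimension at most $2j+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is Lemma \ref{lemmageneric}. The map $x\mapsto(x^{(q)},x)$ is the graph of a morphism, hence a closed immersion, and $\cO(d,d)$ is very ample. So Bertini's theorem shows that $X_{F,q}$ is smooth of dimension $N-1-r$. A positive-dimensional smooth complete intersection of hypersurfaces of degree at least two is connected and lies in no hyperplane. For (2), combine \eqref{eqgeneric}, Lemma \ref{lemmahilbert} with $w=2j+2$, and \eqref{eqd}.
\end{proof}

\subsection{Curves through general points}
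All the rational subvarieties that we construct are linear images of one model. Let $U=k^{2m+j}$, with coordinates $\xi_0,\dots,\xi_m$, $\zeta_0,\dots,\zeta_{m-1}$, $\tau_2,\dots,\tau_j$. Define $\gamma:\bA^j\to U$, $(s,t_2,\dots,t_j)\mapsto\gamma(s,t)$, by
$$\xi_\alpha=s^\alpha,\qquad\zeta_\beta=s^{q+\beta},\qquad\tau_i=t_i.$$
The closure $Y_0$ of its image in $\bP^{2m+j-1}$ is a rational variety of dimension $j$. Fix distinct $c_1,\dots,c_m\in k$ and put $P_i=\gamma(c_i,0)$. These vectors are linearly independent, and they lie on the rational curve $s\mapsto\gamma(s,0)$. Let $\Lambda\subseteq U$ be their span.

Let $R$ be the space of $(d,d)$-forms on $U\times U$. Let $R_0\subseteq R$ consist of the forms vanishing at the $m$ pairs $(P_i^{(q)},P_i)$; it has codimension $m$. Let $I\subseteq R_0$ consist of the forms vanishing at $(y^{(q)},y)$ for all $y\in Y_0$.

\begin{lemma}\label{lemmamodel}
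We have $\dim R/I\leq h_0$. Moreover, every element of $R_0$ agrees on $\Lambda^{(q)}\times\Lambda$ with an element of $I$.
\end{lemma}

\begin{proof}
For $g\in R$, the polynomial $g(\gamma^{(q)},\gamma)$ is a combination of the monomials
$$s^{e_0+e_1q+e_2q^2}\prod_{i=2}^jt_i^{f_i+f'_iq},\qquad e_0\leq md,\quad e_1\leq(m+1)d,\quad e_2,f_i,f'_i\leq d.$$
There are at most $h_0$ of these, which gives the first claim.

For $0\leq\alpha,\beta\leq m-1$, consider the bilinear form $\xi'_{\alpha+1}\xi_\beta-\xi'_\alpha\zeta_\beta$. Its value at $(\gamma(s',t')^{(q)},\gamma(s,t))$ is
$$(s'-s)^q\,(s')^{q\alpha}s^\beta.$$
So it vanishes at $(y^{(q)},y)$ for $y\in Y_0$. By Lagrange interpolation in $(s')^q$ and in $s$, a combination of these forms can take arbitrary values at the pairs $(P_i^{(q)},P_l)$ with $i\neq l$. Let $z'_i$ and $z_l$ be the coordinates on $\Lambda^{(q)}$ and $\Lambda$ for the bases $(P_i^{(q)})$ and $(P_l)$. We have shown that each $z'_iz_l$ with $i\neq l$ is the restriction of such a combination. The restriction of an element of $R_0$ involves only monomials other than the $(z'_i)^dz_i^d$, and each of them is divisible by some $z'_iz_l$ with $i\neq l$. The second claim follows.
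\end{proof}

\begin{proposition}\label{propconnected}
For general $F\in\cF$, the map
$$\{\varphi:U\to k^N\text{ linear and injective},\ \varphi(Y_0)\subseteq X_{F,q}\}\longrightarrow X_{F,q}^m,\qquad\varphi\mapsto(\varphi P_i)_i$$
is dominant.
\end{proposition}

\begin{proof}
For injective $\varphi$ and a $(d,d)$-form $g$ on $k^N\times k^N$, put $\varphi^*g=g(\varphi^{(q)}\cdot,\varphi\,\cdot)\in R$. The map $\varphi^*$ is surjective, and $\varphi(Y_0)\subseteq X_{F,q}$ if and only if $\varphi^*F\in I^r$.

First fix linearly independent vectors $x_1,\dots,x_m\in k^N$. Let $\cF_x\subseteq\cF$ be the linear subspace of tuples vanishing at all $(x_i^{(q)},x_i)$. Let $\Phi_x$ be the variety of injective $\varphi$ with $\varphi P_i=x_i$ for all $i$. It is an open subset of $(k^N)^{m+j}$. For $\varphi\in\Phi_x$, the subspace $\cF_\varphi=\{F:\varphi^*F\in I^r\}$ of $\cF_x$ has codimension
$$\rho=r\dim(R_0/I)\leq r(h_0-m).$$
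These subspaces form a vector bundle $\cJ_x\to\Phi_x$. We claim that $\cJ_x\to\cF_x$ is dominant. Let $\varepsilon$ be the codimension of the closure of its image. Then
\begin{equation}\label{eqlower}
\dim(\cJ_x\times_{\cF_x}\cJ_x)\geq2\dim\Phi_x+\dim\cF_x-2\rho+\varepsilon.
\end{equation}
We bound the left side by projecting to $\Phi_x\times\Phi_x$. The fiber over $(\varphi,\psi)$ is $\cF_\varphi\cap\cF_\psi$.

Suppose that $\varphi(U)\cap\psi(U)$ is exactly the span of the $x_i$. Given $g_1,g_2\in R_0$, Lemma \ref{lemmamodel} allows us to change them by elements of $I$ so that both vanish on $\Lambda^{(q)}\times\Lambda$. In a basis of $k^N$ for which $\varphi(U)$ and $\psi(U)$ are coordinate subspaces, we then find a form $g$ with $\varphi^*g=g_1$ and $\psi^*g=g_2$. So $(\varphi^*,\psi^*):\cF_x\to(R_0/I)^{2r}$ is surjective, and the fiber has codimension $2\rho$ in $\cF_x$.

The remaining pairs $(\varphi,\psi)$ are those for which the $2(m+j)$ vectors defining them become dependent in $k^N/\spn{x_1,\dots,x_m}$. By \eqref{eqrN}, they form a subset of codimension
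$$N-m-2(m+j)+1\geq h_0r-mr\geq\rho,$$
and over them the fibers have codimension at least $\rho$.

Both parts of $\cJ_x\times_{\cF_x}\cJ_x$ therefore have dimension at most $2\dim\Phi_x+\dim\cF_x-2\rho$. By \eqref{eqlower} we get $\varepsilon=0$, as claimed.

Now let $x$ vary. The pairs $(F,x)$ with $F\in\cF_x$ form a vector bundle $\cI$ over the variety of independent $m$-tuples, so $\cI$ is irreducible. The pairs with $F$ in the image of $\cJ_x$ form a constructible subset. It is dense in each $\cF_x$, so it contains a dense open subset $\cI^\circ\subseteq\cI$. By Lemma \ref{lemmabasic}(1), the general fiber of $\cI\to\cF$ is a nonempty open subset of the $m$-th power of the affine cone over $X_{F,q}$, and is thus irreducible. Hence $\cI^\circ$ dominates $\cF$ and is dense in the general fiber.
\end{proof}

\subsection{Bounding the rational curves}
We show that every rational curve on $X_{F,q}$ satisfies equations of degree $O(q)$ in any $j+1$ affine coordinates.

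\begin{proposition}\label{propbound}
There is an integer $e$, depending only on $m,j,d,r,N$, with the following property. Let $k$ be algebraically closed of characteristic $p>0$, let $q\geq e$ be a power of $p$, and let $F$ be $(\lambda,M)$-generic over $k$. Let $x\in X_{F,q}(k(s))$, and let $\ell,\ell_0,\dots,\ell_j$ be linear forms over $k$ with $\ell(x)\neq0$. Then the functions $y_i=\ell_i(x)/\ell(x)$, $0\leq i\leq j$, satisfy a nonzero polynomial equation over $k$ of degree less than $eq$.
\end{proposition}

The proof rests on two lemmas. In both we use the notation of \S\ref{subsectionbands}, the tuple $F$ is $(\lambda,M)$-generic over $\bk$, and $x\in\bP^{N-1}(L)$ is a point with $(\sigma x,x)\in\Gamma_F(L)$.

\begin{lemma}\label{lemmastep}
Let $E$ be a band field, $A=\spn{x}_E$ and $a=\dim A$. Assume that $A$ is not defined over $\bk$ and that $a(\lambda a+1)\leq M$. Then:
\begin{enumerate}
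\item there is a band field $E^+$ with
$$\dim\spn{x}_{E^+}\leq\lambda a^2,\qquad\dim\Loc(x/E^+)>\dim\Loc(x/E);$$
\item $\dim\Loc(x/E)\leq2j+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(u,v)\subseteq E$ be the field given by Lemma \ref{lemmaminimal} for $A$. Replacing $E$ by $E(u,v)$ does not change $\spn{x}_E$ and can only enlarge $\Loc(x/E)$. So we may assume $E=E(u,v)$.

Put $E^\flat=E(qu,v)$. The subspace $A$ is defined over $H(v)$, and by \eqref{eqshift} the subspace $\sigma A$ is defined over $B(qu)$. By Lemma \ref{lemmadisjoint}, these two fields are linearly disjoint over $E^\flat$. Regarding the subspaces as points of the Grassmannian, we obtain
$$\Loc((\sigma A,A)/E^\flat)=\Loc(\sigma A/E^\flat)\times\Loc(A/E^\flat).$$
Thus Lemma \ref{lemmagrid} applies to $Z=\Loc((\sigma x,x,\sigma A,A)/E^\flat)$, and at least one of the following holds:
$$\text{(a)}\quad\dim\spn{x}_{E^\flat}\leq\lambda a^2;\qquad\qquad\text{(b)}\quad\dim\spn{\sigma x}_{E^\flat}\leq\lambda a^2.$$
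In case (a) put $E^+=E^\flat$, and in case (b) put $E^+=\sigma^{-1}E^\flat=E(u,v/q)$. In either case $E^+\subseteq E$ and $\dim\spn{x}_{E^+}\leq\lambda a^2$. By Lemma \ref{lemmaminimal}, $A$ is not defined over $E^+$, so $\spn{x}_{E^+}\neq A$. The varieties $\Loc(x/E)\subseteq\Loc(x/E^+)$ therefore have different spans. As they are irreducible, their dimensions differ. This proves (1).

In case (a) put $E'=\sigma E$. Then $\spn{\sigma x}_{E'}=\sigma A$, and $\spn{x}_{E'}\subseteq\spn{x}_{E^\flat}$ because $E^\flat\subseteq E'$. In case (b) put $E'=E$. Then $\spn{x}_{E'}=A$, and $\spn{\sigma x}_{E'}\subseteq\spn{\sigma x}_{E^\flat}$ for the same reason. In both cases the subvariety
$$W=\Loc((\sigma x,x)/E')\subseteq\Gamma_F$$
has width at most $\lambda a^2\leq M$. One of its projections is $\Loc(\sigma x/\sigma E)$ or $\Loc(x/E)$, so $\dim W\geq\dim\Loc(x/E)$. Now (2) follows from Lemma \ref{lemmabasic}(2).
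\end{proof}

\begin{lemma}\label{lemmatrdeg}
We have $\dim\spn{x}_{\bk}\leq M$ and $\trdeg\bk(\sigma x,x)/\bk\leq2j+1$.
\end{lemma}

\begin{proof}
Choose a band field $E_0$ over which $x$ is defined, so that $\dim\spn{x}_{E_0}=1$. Suppose that, for some $i\leq2j+2$, we have a band field $E_i$ with
$$a_i:=\dim\spn{x}_{E_i}\leq\lambda^{2^i-1},\qquad\dim\Loc(x/E_i)\geq i.$$
Then $a_i(\lambda a_i+1)\leq\lambda^{2^{i+1}}\leq M$. If $\spn{x}_{E_i}$ is not defined over $\bk$, Lemma \ref{lemmastep}(2) shows that $i\leq2j+1$, and Lemma \ref{lemmastep}(1) provides a band field $E_{i+1}$ satisfying the displayed inequalities for $i+1$.

Hence $\spn{x}_{E_i}$ is defined over $\bk$ for some $i\leq2j+2$, and $\dim\spn{x}_\bk\leq a_i\leq M$. Since $\spn{\sigma x}_\bk=\sigma\spn{x}_\bk$, the subvariety $\Loc((\sigma x,x)/\bk)$ of $\Gamma_F$ has width at most $M$. We conclude by Lemma \ref{lemmabasic}(2).
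\end{proof}

\begin{proof}[Proof of Proposition \ref{propbound}]
Suppose that the statement fails for $e=\nu$, for every $\nu\geq1$. We obtain counterexamples $(k_\nu,q_\nu,F_\nu,x_\nu,y_{0,\nu},\dots,y_{j,\nu})$ with $q_\nu\geq\nu$. Their ultraproduct consists of a $(\lambda,M)$-generic tuple $F$ over $\bk$, a point $x\in\bP^{N-1}(L)$ with $(\sigma x,x)\in\Gamma_F(L)$, and elements $y_i\in\bk(x)$. The $2j+2$ elements $y_i,\sigma y_i$ lie in $\bk(\sigma x,x)$. By Lemma \ref{lemmatrdeg}, they satisfy a nonzero polynomial equation over $\bk$, say of degree $b$.

So for almost all $\nu$ there is a nonzero polynomial $G_\nu$ over $k_\nu$, of degree $b$ in $2j+2$ variables, such that
$$G_\nu(T_0,\dots,T_j,T_0^{q_\nu},\dots,T_j^{q_\nu})$$
vanishes at $(y_{0,\nu},\dots,y_{j,\nu})$. Take such a $\nu$ with $\nu>b$. Since $q_\nu>b$, distinct monomials of $G_\nu$ give distinct monomials in $T_0,\dots,T_j$. The displayed polynomial is therefore nonzero, and its degree is at most $bq_\nu<\nu q_\nu$. This contradicts the choice of the $\nu$-th counterexample.
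\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{theoremmain}
Let $m\geq2$ and $j\geq1$, let $d,r,N$ be as in \S\ref{subsectionconstants}, and let $e$ be as in Proposition \ref{propbound}. Let $k$ be algebraically closed of characteristic $p>0$, and let $q\geq e$ be a power of $p$. For all $F$ in a dense open subset of $\cF$, the scheme $X=X_{F,q}$ is a smooth connected complete intersection of dimension $N-1-r$, and:
\begin{enumerate}
\item any $m$ general points of $X$ lie on a rational curve, which is contained in a rational subvariety of $X$ of dimension $j$;
\item $X$ contains no unirational subvariety of dimension greater than $j$;
\item if $j=1$, every rational curve on $X$ has degree less than $eq$.
\end{enumerate}
For fixed $m$ and $j$, every sufficiently large integer occurs as $N-1-r$.
\end{theorem}

\begin{proof}
Choose $F$ as in Lemma \ref{lemmabasic}(1) and Proposition \ref{propconnected}. A general $m$-tuple of points of $X$ is of the form $(\varphi P_i)_i$, with $\varphi$ injective and $\varphi(Y_0)\subseteq X$. It lies on the rational curve $s\mapsto\varphi\gamma(s,0)$, inside the rational variety $\varphi(Y_0)$. This proves (1). These curves form a family of finite type, so $X$ is rationally connected.

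For (2), let $f:Y\dashrightarrow X$ be a rational map from a projective space, and suppose that its image has dimension greater than $j$. There are ratios $y_0,\dots,y_j$ of homogeneous coordinates, with a common denominator, whose pullbacks to $Y$ are algebraically independent over $k$. Let $g_1,\dots,g_b$ be the monomials of degree less than $eq$ in these pullbacks. They are linearly independent, so for general points $z_1,\dots,z_b\in Y$ the matrix $(g_i(z_l))$ is invertible. Choose a morphism $\bP^1\to Y$ whose image contains all $z_l$. Its composite with $f$ is a point of $X(k(s))$ at which $y_0,\dots,y_j$ are defined and satisfy no nonzero equation of degree less than $eq$. This contradicts Proposition \ref{propbound}.

For (3), let $C\subseteq X$ be a rational curve. A general linear projection maps $C$ birationally onto a plane curve of degree $\deg C$. Apply Proposition \ref{propbound} to a parametrization of $C$ and to the two affine coordinates of the plane. It shows that this plane curve lies on a curve of degree less than $eq$. Hence $\deg C<eq$.

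Finally, for fixed $r$, the values of $N-1-r$ allowed by \eqref{eqrN} are the integers from $(h_0-1)r-1$ to $(2h_0-1)r-1$. The intervals for $r$ and $r+1$ overlap, which gives the last assertion.
\end{proof}

\begin{remark}\label{remarklimits}
The canonical bundle of $X$ is $\cO_X(rd(q+1)-N)$, which is ample for $q$ large. So these varieties are not separably uniruled, and their lifts to characteristic zero are not rationally connected. Over $\bC$, rational connectedness implies that every finite set of points lies on a rational curve. In Theorem \ref{theoremmain} the number $m$ is arbitrary, but $X$ depends on it, and the proof of (2) shows that no single one of our examples works for all $m$. The dimension bound given by \eqref{eqrN} is explicit but very large, and our proof gives no explicit value of $e$. Since $e$ does not depend on $p$, one can take $q=p$ for all but finitely many $p$.
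\end{remark}

\begin{corollary}\label{corollarymain}
Let $X$ be as in Theorem \ref{theoremmain}, and let $Y$ be a smooth projective separably rationally connected variety over $k$. Then the image of every rational map $Y\dashrightarrow X$ has dimension at most $j$.
\end{corollary}

\begin{proof}
By \cite[Thm.~IV.3.9]{KolBook}, there is a dense open subset of $Y$ in which every finite set of points lies on the image of a morphism $\bP^1\to Y$. This is the only property of projective space used in the proof of Theorem \ref{theoremmain}(2).
\end{proof}

\end{document}
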